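\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Lip}{{\mathrm{Lip}}}

\title[Intermediate statistics for toral point scatterers]{Poisson statistics on flat tori and intermediate statistics for magnetic point scatterers in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

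\begin{abstract}
We determine the level spacing distribution of a point scatterer on any flat three-torus carrying a generic smooth magnetic field, however weak. It is the law predicted by Bogomolny, Gerland and Schmit. Its distribution function $F$ satisfies
$$
F(\epsilon)\sim\frac{\pi\sqrt3}{4}\,\epsilon^2\quad(\epsilon\to0),\qquad
\tfrac12e^{-2t}\le 1-F(t)\le(1+t)e^{-t}.
$$
The main step is a proof of the Berry--Tabor conjecture for generic Schr\"odinger operators on a fixed flat torus. The local statistics are Poissonian for almost every magnetic potential if $d\ge3$, and for almost every electric potential and quasimomentum if $d\ge5$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Berry and Tabor \cite{BT} predicted that the energy levels of a generic integrable system resemble a Poisson process on the scale of the mean spacing. Chaotic systems should instead show level repulsion and a Gaussian decay of large gaps. \v{S}eba \cite{Seba} proposed an integrable billiard with a delta potential as a model lying between these two.

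\subsubsection{Poisson statistics on flat tori}
For the spectrum of a flat torus, the known results concern correlations of bounded order. Sarnak \cite{Sarnak} found the pair correlation of almost all two-dimensional tori. Results under Diophantine conditions are due to Eskin, Margulis and Mozes \cite{EMM}, to Marklof \cite{Marklof} in the presence of a quasimomentum, and to Kim, Marklof and Welsh \cite{KMW} for three-dimensional boxes. VanderKam \cite{VK} reached correlations of order $d/2$ for almost all tori of dimension $d$. Aistleitner, Blomer and Radziwi{\l}{\l} \cite{ABR} obtained the triple correlation on average for $d=2$.

The spacing distribution depends on correlations of every order. Sinai \cite{Sinai} and Major \cite{Major} did prove a full Poisson law for lattice points near random curves, but their curves are not twice differentiable.

\subsubsection{Toral point scatterers}
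Suppose that the unperturbed levels are replaced by a Poisson process, as in \cite{AS}. Bogomolny, Gerland and Schmit \cite{BGS} (see also \cite{BGiS}) showed that the perturbed levels then have \emph{intermediate statistics}. With periodic boundary conditions, the spacing density behaves like $(\pi\sqrt3/2)s$ at the origin and has an exponential tail.

For the operator itself much less is known. Rudnick and Uebersch\"ar \cite{RU} proved that a fixed self adjoint extension leaves the spacings unchanged in dimension two, while in dimension three it moves the levels by half a spacing on average. For the cubic three-torus, Kurlberg \cite{Kurlberg} bounded the proportion of gaps below $\epsilon$ by $O_\gamma(\epsilon^{4-\gamma})$. Lutsko \cite{Lutsko} has since found the limiting distribution, whose mass below $\epsilon$ has order $\epsilon^5$. That law is arithmetic in origin and has compact support, so it differs from the prediction of \cite{BGS} at both ends.

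\subsection{Results}
We show that a generic magnetic field produces the predicted law on every flat three-torus, the cubic one included. No hypothesis is made on the unperturbed spectrum.

\subsubsection{The operators}
Let $\T=\R^d/\Gamma$ be a flat torus, and let $\Lambda$ be the lattice of those $k$ for which $e^{ik\cdot x}$ is $\Gamma$-periodic. With $D=-i\nabla$, put
$$
H=(D+\alpha+A)^2+V.
$$
Here $\alpha\in\R^d$ is the quasimomentum, $A$ is a smooth real vector field of mean zero, and $V$ is a smooth real function. Let $E_1\le E_2\le\ldots$ be the eigenvalues of $H$, with orthonormal eigenfunctions $\psi_j$. The mean density of levels is
$$
\rho(E):=\frac{\vol(\T)}{(2\pi)^d}\,\frac{d}{dE}\vol\{\xi\in\R^d:|\xi|^2\le E\}\asymp E^{d/2-1}.
$$

We call a random smooth function or vector field \emph{generic} if its Fourier coefficients, one for each pair $\pm k$ (including $k=0$), are independent and have absolutely continuous laws. For example, one may add to any smooth potential a Gaussian Fourier series whose variances are positive and decay as fast as one likes.

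A sequence of levels $(\lambda_j)$ has \emph{local limit} $\zeta$ if the point process $\sum_j\delta_{\rho(E)(\lambda_j-E)}$, with $E$ uniform in $[0,X]$, converges in distribution to $\zeta$ as $X\to\infty$. It has \emph{spacing distribution} $F$ if, for all $t>0$,
$$
\lim_{X\to\infty}\frac{|\{j:0<\lambda_j\le X,\ \rho(\lambda_j)(\lambda_{j+1}-\lambda_j)\le t\}|}{|\{j:0<\lambda_j\le X\}|}=F(t).
$$

For $d=3$, a point scatterer at $x_0$ is a self adjoint extension, other than $H$, of the restriction of $H$ to functions vanishing near $x_0$. The extensions are indexed by $1/\nu\in\R$. By Krein's formula (cf.\ \cite{RU}), the spectrum is obtained from that of $H$ by deleting one level at each pole of
$$
G(\lambda):=\sum_j|\psi_j(x_0)|^2\Big(\frac1{E_j-\lambda}-\frac{E_j}{E_j^2+1}\Big)
$$
and inserting one at each solution of $G(\lambda)=1/\nu$.

Let $\Pi$ be the Poisson process of intensity one on $\R$. The limit
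$$
\Phi(z):=\lim_{M\to\infty}\sum_{e\in\Pi,\ |e|\le M}\frac1{e-z}
$$
exists almost surely by martingale convergence. It has exactly one zero between any two consecutive points of $\Pi$, and we write $Z$ for the stationary process of its zeros. Adding a point at $0$ to $\Pi$ turns $\Phi$ into $\Phi(z)-1/z$. Let $z_-<0<z_+$ be the zeros of this function adjacent to $0$. By Slivnyak's theorem, the typical gap of $Z$ has distribution function
$$
F(t):=\Prob(z_+-z_-\le t).
$$

\subsubsection{Statement of the main results}

\begin{thm}\label{thm:poisson}
Let $\T$ be any flat torus of dimension $d$, and assume one of the following.
\begin{enumerate}
\item[(a)] $d\ge3$, $V$ is fixed, and the vector potential $\alpha+A$ is generic.
\item[(b)] $d\ge5$, $A=0$, $V$ is generic, and $\alpha$ is independent of $V$ with an absolutely continuous law.
\end{enumerate}
Then almost surely the spectrum of $H$ has local limit $\Pi$ and spacing distribution $1-e^{-t}$.
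\end{thm}

\begin{thm}\label{thm:seba}
Let $d=3$ and assume {\rm(a)}. Almost surely, for every $x_0\in\T$ and every $\nu$, the spectrum of the point scatterer has local limit $Z$ and spacing distribution $F$.
\end{thm}

The next statement concerns only the limit law. The constant and the exponential decay were found in \cite{BGS,BGiS}; we include a short proof.

\begin{prop}\label{prop:law}
The function $F$ is continuous, $F(\epsilon)\sim(\pi\sqrt3/4)\epsilon^2$ as $\epsilon\to0$, and $\frac12e^{-2t}\le1-F(t)\le(1+t)e^{-t}$ for all $t\ge0$.
\end{prop}

\subsection{Discussion}
The metric is never varied, so the classical limit is the geodesic flow of the given flat torus. Only lower order terms are generic. They act through second order perturbation theory: a Fourier mode $k$ of $A$ shifts the level with momentum $\xi$ by an amount of order one, and this shift has a double pole along $k\cdot\xi=0$. For $d\ge3$ it spans many mean spacings. Different modes have different poles, so by varying enough modes we can move any fixed number of levels independently. An electric potential gives shifts of order $|\xi|^{-2}$, which is why (b) requires $d\ge5$.

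The argument uses infinitely many parameters. It does not cover $A=V=0$, where the Berry--Tabor conjecture remains open. Nor does it cover $d=2$, where the shifts are only comparable to the mean spacing.

Several ingredients are borrowed. The expansion of non-resonant eigenvalues goes back to Feldman, Kn\"orrer and Trubowitz \cite{FKT} and Friedlander \cite{Friedlander}; see \cite{PS} for magnetic potentials. Computing the mean and variance of a correlation sum over parameters is the method of \cite{Sarnak,VK}, and Zelditch \cite{Zelditch} averaged over lower order terms. The average over $\alpha$ is Kendall's device \cite{Kendall}. That invariance under many shears forces Poisson statistics is an idea from the theory of stationary line and flat processes \cite{Kallenberg}. Scaling limits of random Herglotz functions such as $G$ were studied by Aizenman and Warzel \cite{AW}.

\section{Spectral background}

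Throughout, $R^2$ runs over the powers of $2$, and $I_R:=[R^2,qR^2]$ for a fixed rational $q\in(1,2]$. As $q$ is arbitrary, it suffices to establish the local limits with $E$ uniform in $I_R$. We write $\EE_E$ and $\EE_\alpha$ for the averages over $I_R$ and $\R^d/\Lambda$, and $\langle\cdot\rangle$ for the mean over $\T$.

Let $\cA:=\{R/2\le|\xi|\le2R\}$ and $\delta:=1/(100d)$. The direction of $\xi$ is the point $\omega_\xi=\pm\xi/|\xi|$ of projective space $\PP$. We give $\PP$ the metric $\dist(\omega,\omega')=|\omega\wedge\omega'|$ and the uniform probability measure $d\omega$. Fix a smooth even $\vartheta:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $(-2,2)$. Implied constants may depend on $\T$, $q$ and finitely many $C^n$ norms of $A$ and $V$.

\subsection{Quasimodes}
Call $\xi\in\cA$ \emph{non-resonant} if
$$
|k\cdot\xi|\ge2R^{1-\delta}|k|^{-d-1}\quad\text{for all }k\in\Lambda\setminus\{0\}.
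$$
The resonant set has volume $O(R^{d-\delta})$. By Borel--Cantelli, for almost every $\alpha$ it contains $O(R^{d-\delta/2})$ points of $\Lambda+\alpha$.

\begin{lem}\label{lem:quasi}
There is a smooth real function $\mu=\mu_R$, independent of $\alpha$ and supported in $R/4\le|\xi|\le4R$, which satisfies
\begin{equation}\label{eq:symbol}
\partial^\beta\mu\ll_\beta R^{2\delta-(1-\delta)|\beta|}
\end{equation}
and has the following property. Put $\lambda(\xi):=|\xi|^2+\mu(\xi)$. For each non-resonant $\xi\in(\Lambda+\alpha)\cap\cA$ there is a function $\varphi_\xi$ with
$$
\|(H-\lambda(\xi))\varphi_\xi\|\ll R^{-10d},\qquad \vol(\T)|\varphi_\xi(x)|^2=1+O(R^{-1/2})\quad(x\in\T).
$$
Moreover, some self adjoint $H'$ with $\|H-H'\|\ll R^{-5d}$ has orthonormal eigenfunctions $\varphi'_\xi$, with eigenvalues $\lambda(\xi)$, such that $\|\varphi'_\xi-\varphi_\xi\|\ll R^{-5d}$.
\end{lem}

\begin{proof}
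For $|\xi|\asymp R$, let $\cL$ be the Fourier multiplier on $\T$ with symbol
$$
\vartheta(R^{\delta-1}|k|^{d+1}k\cdot\xi)/(k\cdot\xi),
$$
taken to be $0$ when $k\cdot\xi=0$. The symbol is real and odd in $k$. For non-resonant $\xi$, the operator $\cL$ inverts $\xi\cdot D$ on functions of mean zero. Define the real function $\theta:=i\cL(\xi\cdot A)$, and put
$$
B:=A+\nabla\theta,\qquad P:=(D+B)^2+V.
$$
Starting from $w_0=1$, set
$$
\mu_n:=\langle Pw_n\rangle,\qquad w_{n+1}:=-\tfrac12\cL\Big(Pw_n-\sum_{i\le n}\mu_iw_{n-i}\Big).
$$
The bracket has mean zero, since $\langle w_n\rangle=0$ for $n\ge1$.

At the cost of finitely many derivatives in $x$, the operator $\cL$ gains a factor $R^{\delta-1}$, and so does each differentiation in $\xi$. Hence, in every $C^j(\T)$ norm,
\begin{equation}\label{eq:sizes}
\theta,B\ll R^\delta,\qquad w_n\ll R^{-n(1-3\delta)},\qquad \mu_n\ll R^{2\delta-n(1-3\delta)},
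\end{equation}
with a further factor $R^{\delta-1}$ for each $\xi$-derivative. Let $\mu$ be the real part of $\sum_{n\le20d}\mu_n$, multiplied by a smooth cutoff in $\xi/R$ that equals $1$ on $\cA$. Then \eqref{eq:symbol} holds.

Now let $\xi\in\Lambda+\alpha$ be non-resonant. Then $\xi\cdot B=0$, so conjugation by $e^{i(\xi-\alpha)\cdot x+i\theta}$ turns $H$ into $|\xi|^2+2\xi\cdot D+P$. Let $\varphi_\xi$ be the normalization of $e^{i(\xi-\alpha)\cdot x+i\theta}\sum_{n\le20d}w_n$. By the recursion it is a quasimode for $|\xi|^2+\sum_{n\le 20d}\mu_n$ with error $O(R^{-10d})$. As $H$ is self adjoint, the imaginary part of this number is also $O(R^{-10d})$. Together with \eqref{eq:sizes}, this proves both claims on $\varphi_\xi$.

We next check that $(\varphi_\xi,\varphi_{\xi+h})\ll R^{-10d}$ for $h\ne0$. If $|h|>R^{1/(2d+6)}$ we integrate by parts, since each derivative of $e^{i\theta}$ costs only $R^\delta$. For smaller $h$, non-resonance gives $|h\cdot\xi|\ge R^{1/2}$. Then $|\lambda(\xi+h)-\lambda(\xi)|\ge1$, and the bound follows from self adjointness.

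Thus the Gram matrix differs from the identity by $O(R^{-9d})$ in norm. Multiplying by its inverse square root gives an orthonormal family $\varphi'_\xi$. Let $U$ be the corresponding isometry and $D_0$ the diagonal matrix of the $\lambda(\xi)$. Then $\|HU-UD_0\|\ll R^{-5d}$, and we take $H'=UD_0U^*+(1-UU^*)H(1-UU^*)$.
\end{proof}

We shall use H\"ormander's pointwise Weyl law \cite{Hormander}: uniformly in $x$, for $X\ge1$,
\begin{equation}\label{eq:weyl}
\vol(\T)\sum_{E_j\le X}|\psi_j(x)|^2=\int_0^X\rho(u)\,du+O(X^{(d-1)/2}).
\end{equation}
For $E\in I_R$ and $\xi\in\Lambda+\alpha$, put
$$
a_\xi:=\rho(E)(\lambda(\xi)-E),\qquad x_\xi:=(a_\xi,\omega_\xi).
$$

\begin{cor}\label{cor:model}
For almost every $\alpha$ and every fixed $M$, the following holds for all but a proportion $o(1)$ of $E\in I_R$. The numbers $\rho(E)(E_j-E)$ in $[-M,M]$ can be matched bijectively with the $a_\xi$ in $[-M,M]$, with error $o(1)$.
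\end{cor}

\begin{proof}
The ordered eigenvalues of $H$ and $H'$ differ by $O(R^{-5d})$. By \eqref{eq:weyl}, the non-resonant $\lambda(\xi)$ account for all but $o(R^d)$ of the eigenvalues of $H'$ in $[R^2/2,3R^2]$. Each remaining eigenvalue, and each resonant $\xi$, affects a proportion $O(R^{-d})$ of the energies. The energies for which some $a_\xi$ is within $o(1)$ of $\pm M$ are also negligible.
\end{proof}

\subsection{Dependence on the potential}\label{sec:param}
Fix $m_0\ge2$. Choose a finite set $\cK\subset\Lambda\setminus\{0\}$ of pairwise non-parallel vectors on which no nonzero homogeneous polynomial of degree at most $4m_0$ vanishes identically. To each $k\in\cK$ we attach a parameter $s_k$.

In case (a), let $c_j$ be the component of $\hat A(jk)$ orthogonal to $k$. Put $Q_k:=\sum_{j=1}^d\operatorname{Re}(c_jc_j^*)$, a symmetric matrix on $k^\perp$. The map $(\hat A(jk))_{j\le d}\mapsto Q_k$ is a submersion off the null set where $Q_k$ is singular. We write $Q_k=Q_k^0+\frac12s_kI$ with $Q_k^0$ traceless, and complete $(s_k,Q_k^0)$ to local coordinates. In case (b) we use the coordinates $s_k:=\frac12|\hat V(k)|^2$ and $\arg\hat V(k)$.

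By Fubini's theorem we may freeze all other coordinates and argue for Lebesgue almost every $(\alpha,s)$, with $s=(s_k)_{k\in\cK}$ in a small closed box. All estimates are uniform on a neighborhood of the box. Put $(r,\kappa)=(0,d-2)$ in case (a) and $(r,\kappa)=(2,0)$ in case (b), and define
$$
f_k(\omega):=\kappa+\frac{|k|^2}{(k\cdot\omega)^2},\qquad f:=(f_k)_{k\in\cK}.
$$

\begin{lem}\label{lem:deriv}
If $\xi\in\cA$ and $|k\cdot\omega_\xi|\ge R^{-\delta/2}$ for all $k\in\cK$, then
$$
\frac{\partial\lambda(\xi)}{\partial s_k}=|\xi|^{-r}\big(f_k(\omega_\xi)+O(R^{-9/10})\big).
$$
\end{lem}

\begin{proof}
The bounds \eqref{eq:sizes} also hold for $s$-derivatives, and the cutoff in $\cL$ equals $1$ on the modes that depend on $s$.

In case (a) we have $\mu_0=\langle|B|^2+V\rangle$ and $\hat B(jk)=c_j-k(\xi\cdot c_j)/(\xi\cdot k)$. With $\omega=\omega_\xi$, the modes $\pm jk$, $1\le j\le d$, therefore contribute
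$$
2\tr Q_k+\frac{2|k|^2\,\omega^TQ_k\,\omega}{(k\cdot\omega)^2}
$$
to $\mu_0$. The $s_k$-derivative of this is $f_k(\omega)$. The terms with $n\ge1$ are $O(R^{5\delta-1})$.

In case (b), $\mu_0=\langle V\rangle$, and $w_1=-\frac12\cL V$ is purely imaginary. The symbol of $\cL$ is odd, so $\mu_1=0$. It is real, so
$$
\mu_2=\langle|Dw_1|^2\rangle+\big\langle(V-\langle V\rangle)|w_1|^2\big\rangle.
$$
For non-resonant $\xi$ we have $V-\langle V\rangle=-2\xi\cdot Dw_1$. The second term is then the mean of a derivative and vanishes. We may therefore omit it from the definition of $\mu$ for all $\xi$, without affecting Lemma~\ref{lem:quasi}, and we do so. The modes $\pm k$ contribute $s_k|k|^2/(k\cdot\xi)^2$ to the first term. The terms with $n\ge3$ are $O(R^{11\delta-3})$.
\end{proof}

\subsection{Averages over the quasimomentum}
We begin with three elementary facts. By \eqref{eq:symbol} and polar coordinates, for $E\in I_R$ and $|\lambda-E|\le 2R^2/3$, and more generally for $\lambda\asymp R^2$,
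\begin{equation}\label{eq:polar}
\EE_\alpha\sum_{\xi\in\Lambda+\alpha}\delta_{(\lambda(\xi),\omega_\xi)}=(1+O(R^{-1}))\,\rho(\lambda)\,d\lambda\,d\omega.
\end{equation}
For any set $S\subset(\Lambda+\alpha)\cap\cA$ and any $w>0$,
\begin{equation}\label{eq:first}
\EE_E|\{\xi\in S:|a_\xi|\le w\}|\ll w|S|R^{-d}.
\end{equation}
Finally, counting $\xi\in(\Lambda+\alpha)\cap\cA$, we have for $\sigma\ge R^{-1/2}$, $\omega\in\PP$ and $k\in\cK$
\begin{equation}\label{eq:caps}
|\{\xi:\dist(\omega_\xi,\omega)\le\sigma\}|\ll\sigma^{d-1}R^d,\qquad
|\{\xi:|k\cdot\omega_\xi|\le\sigma\}|\ll\sigma R^d.
\end{equation}

\begin{lem}\label{lem:var}
Let $\chi$ be smooth and supported in the ball of radius $4$, and let $g\in L^2(\R)$. Put $N(\alpha,E):=\sum_{\xi\in\Lambda+\alpha}\chi(\xi/R)g(\lambda(\xi)-E)$. Then
$$
\EE_E\EE_\alpha|N-\EE_\alpha N|^2\ll\|\chi\|_{C^{d+1}}^2\,\|g\|_2^2\,R^{d-2}.
$$
\end{lem}

\begin{proof}
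Put $\Psi(\xi):=\chi(\xi/R)e^{it\lambda(\xi)}$ and $S(\alpha):=\sum_{\xi\in\Lambda+\alpha}\Psi(\xi)$. By Plancherel's theorem in $E$, it suffices to show that $S$ has variance $O(\|\chi\|_{C^{d+1}}^2R^d)$ for every real $t$. Let $c>0$ be small.

If $|t|\le c/R$, then $t\lambda(\xi)-\gamma\cdot\xi$ has gradient $\gg|\gamma|$ for $\gamma\in\Gamma\setminus\{0\}$. Integration by parts bounds the corresponding Fourier coefficient of $S$ by $O(\|\chi\|_{C^{d+1}}R^d(R|\gamma|)^{-d-1})$, and Parseval's identity gives the claim.

If $|t|>c/R$, we use
$$
\EE_\alpha|S|^2=\frac1{\vol(\R^d/\Lambda)}\sum_{h\in\Lambda}\int\Psi(\xi+h)\overline{\Psi(\xi)}\,d\xi .
$$
As a function of $\xi/R$, the phase $t(\lambda(\xi+h)-\lambda(\xi))$ has gradient $\gg|t|R|h|$, and its derivatives up to order $d+2$ are $O(|t|R|h|)$. The integral is therefore $O(\|\chi\|^2_{C^{d+1}}R^d(1+|h|)^{-d-1})$, which we sum over $h$.
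\end{proof}

\begin{lem}\label{lem:pairs}
Let $0<w\le1$ and $R^{-1/2}\le\sigma\le1$. Count the pairs $\xi\ne\xi'$ in $\Lambda+\alpha$ with $\lambda(\xi),\lambda(\xi')\in[E-w,E+w]$ and $\dist(\omega_\xi,\omega_{\xi'})\le\sigma$. The mean of this number over $\alpha$ and $E$ is $O(\sigma^2w^2R^{2d-4})$.
\end{lem}

\begin{proof}
Write $\xi'=\xi+h$. Averaging over $\alpha$ replaces the sum over $\xi$ by an integral, and averaging over $E$ gives a factor $O(w/R^2)$. The Hessian of $\lambda$ is $2I+o(1)$. Hence $|\lambda(\xi+h)-\lambda(\xi)|\le2w$ confines $\xi$ to length $O(w/|h|)$ on each line parallel to $h$.

Since $|\xi|-|\xi'|\ll1$, either $|h|\ll\sigma R$, or $|h|\asymp R$ and $|2\xi+h|\ll\sigma R$. The total volume is thus
$$
\ll\sum_{0<|h|\ll\sigma R}\frac{wR^{d-1}}{|h|}+R^d(\sigma R)^{d-1}\frac wR\ll\sigma^{2}wR^{2d-2}.\qedhere
$$
\end{proof}

\subsection{Moving several levels at once}
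Let $\tau$ be a random vector in $\R^\cK$ with a smooth compactly supported density $p$. From now on $C$ denotes constants depending only on $d$ and $m_0$.

\begin{lem}\label{lem:interp}
Let $m\le2m_0$ and $0<\eta<1/2$. Suppose that $\omega_1,\dots,\omega_m\in\PP$ satisfy $|k\cdot\omega_i|\ge\eta$ for all $k\in\cK$, and put $X_i:=\tau\cdot f(\omega_i)$.
\begin{enumerate}
\item[(i)] If the $\omega_i$ are $\eta$-separated, then $(X_i)$ has a density. This density and its first derivatives, including those in the $\omega_i$, are $O(\eta^{-C})$.
\item[(ii)] Call a pair $\{i,j\}$ close if $d_{ij}:=\dist(\omega_i,\omega_j)<\eta/2$. If the close pairs are disjoint, then for intervals $J_i$ of length $w\le1$,
$$
\Prob(X_i\in J_i\text{ for all }i)\ll\eta^{-C}w^m\prod_{\{i,j\}\text{ close}}\min(1/d_{ij},1/w).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that the $\omega_i$ are distinct and divided into singletons and pairs. Assume that different groups are at distance at least $t$, and that $d_{ij}\le ct$ within each pair, with $c$ a small constant. We claim that for all $\beta\in\R^m$,
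\begin{equation}\label{eq:lower}
\Big|\sum_i\beta_if(\omega_i)\Big|\gg t^{2m}\Big(\sum_{\text{singletons}}|\beta_i|+\sum_{\text{pairs }i<j}\big(|\beta_i+\beta_j|+d_{ij}|\beta_j|\big)\Big).
\end{equation}

Assume that the left side is at most $1$, and consider the rational function
$$
h(k):=\sum_i\beta_i\Big(\kappa+\frac{k\cdot k}{(k\cdot\omega_i)^2}\Big),\qquad k\in\C^d.
$$
Then $h(k)\prod_i(k\cdot\omega_i)^2$ is a homogeneous polynomial of degree $2m$. It is $O(1)$ on $\cK$, and hence on bounded subsets of $\C^d$.

Let $i$ be the first index of a group. Choose a unit vector $k_0\perp\omega_i$ with $|k_0\cdot\omega_j|\gg d_{ij}$ for all $j\ne i$; a random choice works with positive probability. Put $k(z)=k_0+z\omega_i$ and consider the circle $|z|=c^{1/2}t$. On it $|k(z)\cdot\omega_j|\gg t$ for every $j$, so $h(k(z))\ll t^{-2m}$. Inside it, the polar part of $h(k(z))/(1+z^2)$ is
$$
\frac{\beta_i}{z^2}+\frac{\beta_j}{(\omega_i\cdot\omega_j)^2(z-z_0)^2},\qquad |z_0|\asymp d_{ij},
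$$
where the second term is present only if $i$ has a partner $j$. Integrate against $z^2\,dz$ and $z\,dz$, and note that $(\omega_i\cdot\omega_j)^2=1-d_{ij}^2$. This bounds the terms of the group in \eqref{eq:lower} by $O(t^{-2m})$, proving the claim.

For (i), take $t=\eta$ with no pairs. The density at $x$ is
$$
(2\pi)^{-m}\int\hat p\Big(\sum_i\beta_if(\omega_i)\Big)e^{i\beta\cdot x}\,d\beta.
$$
Here $\hat p$ is a Schwartz function, and $f$ and its first derivatives are $O(\eta^{-3})$. So the bounds follow from \eqref{eq:lower}.

For (ii), first discard one member of each close pair with $d_{ij}\le w$. By the pigeonhole principle there is a $t$ with $\eta\ll t<\eta/2$ such that no $d_{ij}$ lies in $(ct,t)$. For each pair with $d_{ij}\le ct$, replace $X_j$ by $(X_j-X_i)/d_{ij}$, which must lie in an interval of length $2w/d_{ij}$. By \eqref{eq:lower} and Fourier inversion, the resulting vector has density $O(\eta^{-C})$.
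\end{proof}

\section{Proof of Theorem~\ref{thm:poisson}}

Keep the notation of Section~\ref{sec:param}. With $\varepsilon>0$ small in terms of $d$ and $m_0$, set
$$
\eta:=R^{-\varepsilon},\quad T:=\eta^{-1/(2m_0)},\quad W:=\eta^{-3},\quad \ell:=R^{5/2-d},\quad L:=\rho(E)\ell\asymp R^{1/2}.
$$
Take $(\alpha,s)$ uniform and $\tau$ independent of it, and write
$$
s=s^0+R^r\ell\,\tau.
$$
The assumptions on $d$ give $R^r\ell\le R^{-1/2}$. Hence the law of $(\alpha,s^0,\tau)$ is dominated by a constant multiple of the product law, with $s^0$ uniform in a slightly larger box. In estimating expectations we may thus fix $s^0$ and average over $\alpha$ and $\tau$. We shall often use that nonnegative quantities with expectation $O(R^{-c})$, $c>0$, tend to zero almost surely.

Let $b_\xi:=(\lambda(\xi)|_{s=s^0}-E)/\ell$ and $c_E:=(R^2/E)^{r/2}\in[\frac12,1]$. Suppose that $|k\cdot\omega_\xi|\ge\eta$ for all $k\in\cK$, and that $|a_\xi|\le T$ or $|b_\xi|\le W$. Then $|\xi|^2=E+O(R^{2\delta})$, and Lemma~\ref{lem:deriv} gives
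\begin{equation}\label{eq:linear}
a_\xi=L\big(b_\xi+c_E\,\tau\cdot f(\omega_\xi)\big)+O(R^{-2/5}).
\end{equation}
In particular $|a_\xi|\le T$ forces $b_\xi\ll\eta^{-2}$.

\subsection{Good energies}
Define a measure on $\R\times\PP$ by
$$
\mathfrak m_E:=\frac1L\sum_{|b_\xi|\le W}\delta_{(b_\xi,\omega_\xi)}.
$$
Let $\|\cdot\|_\Lip$ be the sum of the supremum norm and the Lipschitz constant. We call $E$ \emph{good} if
\begin{equation}\label{eq:good1}
\Big|\int\Psi\,d\mathfrak m_E-\int\Psi\,db\,d\omega\Big|\le R^{-\delta/2}\|\Psi\|_\Lip
\end{equation}
for all $\Psi$ supported in $|b|\le W$, and
\begin{equation}\label{eq:good2}
(\mathfrak m_E\times\mathfrak m_E)\{\dist(\omega,\omega')\le\sigma\}\le W^3\sigma\qquad(R^{-1/2}\le\sigma\le1).
\end{equation}
This property depends on $\alpha$ and $s^0$ only.

\begin{lem}\label{lem:good}
Almost surely, the proportion of good $E\in I_R$ tends to one.
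\end{lem}

\begin{proof}
Take a smooth partition of unity on $[-W,W]\times\PP$ at scale $R^{-\delta}$, consisting of $O(WR^{d\delta})$ product functions. For each of them, Lemma~\ref{lem:var} shows that $L^{-1}$ times its sum over the points $(b_\xi,\omega_\xi)$ has variance $O(R^{(2d+2)\delta-1/2})$. The mean is given by \eqref{eq:polar}. By Chebyshev's inequality, all these sums are within $R^{-(d+1)\delta}$ of their means, except for a proportion $O(R^{-1/3})$ of the pairs $(\alpha,E)$. This gives \eqref{eq:good1}, even with $O(WR^{-\delta})$ in place of $R^{-\delta/2}$.

By Lemma~\ref{lem:pairs}, and \eqref{eq:first} for the diagonal, the left side of \eqref{eq:good2} has mean $\ll W^2\sigma^2+WR^{-1/2}\ll W^2\sigma$. Applying Markov's inequality for dyadic $\sigma$, we see that \eqref{eq:good2} fails with probability $O(W^{-1}\log R)$.
\end{proof}

\subsection{Correlations of separated directions}
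Put
$$
\Theta(\omega_1,\dots,\omega_m):=\prod_{i<j}\vartheta\big(\dist(\omega_i,\omega_j)/\eta\big)\prod_i\prod_{k\in\cK}\vartheta(k\cdot\omega_i/\eta).
$$

\begin{prop}\label{prop:corr}
Let $m\le m_0$. Let $g=g_{R,E}$ be real functions on $(\R\times\PP)^m$, measurable in $E$, with $\|g\|_\Lip\ll1$ and supported where all $|a_i|\le T$. Put
$$
Y(E):=\sum_{\xi_1,\dots,\xi_m}(\Theta g)(x_{\xi_1},\dots,x_{\xi_m}).
$$
Then almost surely $\EE_E\big[1_{E\ \mathrm{good}}\,(Y(E)-\int g)\big]\to0$.
\end{prop}

\begin{proof}
Put $y(E):=\int\Theta g$. As $y(E)-\int g\ll T^m\eta\le\eta^{1/2}$, it suffices to prove, uniformly in $\alpha$ and $s^0$, that
\begin{equation}\label{eq:goal}
\EE_\tau\Big(\EE_E\big[1_{E\ \mathrm{good}}(Y(E)-y(E))\big]\Big)^2\ll R^{-c}
\end{equation}
for some $c>0$. Let $E$ and $E'$ be good. By \eqref{eq:good2}, $\mathfrak m_E$ and $\mathfrak m_{E'}$ have mass at most $W^{3/2}$.

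\emph{The mean.} For a tuple with $\Theta\ne0$, let $p_\omega$ be the density of $(c_E\,\tau\cdot f(\omega_{\xi_i}))_i$. By \eqref{eq:linear} and Lemma~\ref{lem:interp}(i),
$$
\EE_\tau\,g(x_{\xi_1},\dots,x_{\xi_m})=L^{-m}\Big(p_\omega(-b_{\xi_1},\dots,-b_{\xi_m})\int g(a,\omega)\,da+O(\eta^{-C}R^{-2/5})\Big).
$$
Only tuples with all $b_{\xi_i}\ll\eta^{-2}$ contribute. The function $\Theta(\omega)p_\omega(-b)\int g\,da$ has Lipschitz norm $O(\eta^{-C})$ and integral $y(E)$. Applying \eqref{eq:good1} in each variable in turn, we obtain
\begin{equation}\label{eq:mean}
\EE_\tau Y(E)=y(E)+O(\eta^{-C}R^{-\delta/2}).
\end{equation}

\emph{The second moment.} The product $Y(E)Y(E')$ is a sum over two tuples $(\xi_i)$ and $(\xi'_j)$. Let $R^{-1/2}\le\eta'\le\eta^2$, and split the sum using the weights $\Xi$ and $1-\Xi$, where
$$
\Xi:=\prod_{i,j}\vartheta\big(\dist(\omega_{\xi_i},\omega_{\xi'_j})/\eta'\big).
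$$
In the first part all $2m$ directions are $\eta'$-separated. The argument for \eqref{eq:mean}, with $\eta'$ in place of $\eta$, shows that this part has expectation
$$
y(E)y(E')+O(T^{2m}\eta')+O(\eta'^{-C}R^{-\delta/2}).
$$

For the second part, define
$$
\Delta(E,E'):=\iint\min\big(1/\dist(\omega,\omega'),R^{1/2}\big)\,d\mathfrak m_E\,d\mathfrak m_{E'},
$$
and let $\Delta'(E,E')$ be the same integral restricted to $\dist(\omega,\omega')\le2\eta'$. Partition $\PP$ into cells of diameter at most $\sigma$, each within distance $\sigma$ of $O(1)$ others. Then Cauchy--Schwarz and \eqref{eq:good2} give $(\mathfrak m_E\times\mathfrak m_{E'})\{\dist\le\sigma\}\ll W^3\sigma$. Hence $\Delta\ll W^3\log R\ll\eta^{-C}$.

Each of the two tuples is $\eta$-separated. So the close pairs among the $2m$ directions are disjoint, and each has one member in either tuple. If $\Xi\ne1$, one of these pairs is at distance at most $2\eta'$. Apply Lemma~\ref{lem:interp}(ii) with $w\asymp TR^{-1/2}$, and sum over the tuples. The second part has expectation
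$$
\ll\eta^{-C}(1+\Delta)^{m-1}\Delta'(E,E')\ll\eta^{-C}\Delta'(E,E').
$$

The average over $E$ of the $\omega$-marginal of $\mathfrak m_E$ is $\ll WR^{-d}\sum_{\xi\in\cA}\delta_{\omega_\xi}$. By \eqref{eq:caps}, it follows that $\EE_E\EE_{E'}\Delta'\ll W^2\eta'$. Altogether, the left side of \eqref{eq:goal} is
$$
\ll\eta'^{-C}R^{-\delta/2}+\eta^{-C}\eta'.
$$
Taking $\eta'=R^{-\delta/(4C)}$, and then $\varepsilon$ small enough, proves \eqref{eq:goal}.
\end{proof}

We also record that, almost surely,
\begin{equation}\label{eq:close}
\EE_E\big|\{\xi\ne\xi':|a_\xi|,|a_{\xi'}|\le T,\ \dist(\omega_\xi,\omega_{\xi'})\le2\eta\}\big|\to0.
\end{equation}
Indeed, the expectation is $O(T^2\eta^2)$ by Lemma~\ref{lem:pairs}.

\subsection{Identifying the limit}
The statements below are needed only for countably many $m_0$, $q$ and test functions, so we may discard all the exceptional null sets at once. Regard $\sum_\xi\delta_{x_\xi}$ as a point process on $\R\times\PP$ whose only randomness is $E\in I_R$. By \eqref{eq:first} these processes are tight. Let $\zeta$ be a subsequential limit. We show that for $m<m_0$ its $m$-th factorial moment measure is $(da\,d\omega)^m$.

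By \eqref{eq:first} and \eqref{eq:caps}, no point of $\zeta$ has $k\cdot\omega=0$ with $k\in\cK$. Now fix $\sigma>0$. By these two bounds, Lemma~\ref{lem:good}, \eqref{eq:close} and Proposition~\ref{prop:corr} with $m=2$, a bounded window contains two points with directions within $\sigma$ with probability $O(\sigma)+o(1)$. Hence the points of $\zeta$ have distinct directions.

It therefore suffices to test against $g_1\otimes\dots\otimes g_m$, where the $g_i\ge0$ are Lipschitz with compact supports $S_i$. We may assume that the projections of the $S_i$ to $\PP$ are disjoint and avoid every $k^\perp$, $k\in\cK$. For large $R$ we have $\Theta=1$ on $\prod_iS_i$, so $Y=\prod_i\sum_\xi g_i(x_\xi)$. Proposition~\ref{prop:corr} gives
$$
\EE_E[1_{\mathrm{good}}Y]\to\prod_i\int g_i.
$$
To pass to $\zeta$ we need uniform integrability of $1_{\mathrm{good}}Y$. Let $N$ count the points in $\bigcup_iS_i$. Since $Y\ll N^m$, it is enough to show that $\EE_E[1_{\mathrm{good}}YN]$ stays bounded.

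The product $YN$ is a sum over $(m+1)$-tuples. Those whose last point repeats an earlier one contribute at most $mY$. Those with $\Theta=1$ have bounded mean, by Proposition~\ref{prop:corr} for $m+1$. In the remaining tuples the last point is new, and its direction is within $2\eta$ of one of the others. All $b_\xi$ involved are $O(1)$. We apply Lemma~\ref{lem:interp}(ii) with a fixed constant in place of $\eta$ and with $w\asymp1/L$, and use \eqref{eq:good1} to sum over the other $m-1$ points. For good $E$, the $\tau$-expectation of the number of these tuples is
$$
\ll L^{-2}\sum_{\substack{\xi\ne\xi',\ \ b_\xi,b_{\xi'}\ll1\\ \dist(\omega_\xi,\omega_{\xi'})\le2\eta}}\min\big(1/\dist(\omega_\xi,\omega_{\xi'}),R^{1/2}\big).
$$
By Lemma~\ref{lem:pairs} and a dyadic decomposition, the mean of this over $\alpha$ and $E$ is $O(\eta)$. So these tuples contribute $o(1)$ almost surely.

The function $\lambda$ does not depend on $m_0$. Letting $m_0$ grow, we see that all factorial moment measures of $\zeta$ are those of the Poisson process, which is determined by them. Thus
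\begin{equation}\label{eq:poisson}
\sum_\xi\delta_{a_\xi}\to\Pi\quad\text{in distribution},
\end{equation}
and by Corollary~\ref{cor:model} the spectrum of $H$ has local limit $\Pi$.

\subsection{From local limits to spacings}\label{sec:spacings}
For $t>0$, let $n_t(E)$ be the number of rescaled levels in $[0,1]$ that are followed by a gap longer than $t$. This is a functional of the rescaled configuration, bounded by $1+1/t$. It is almost surely continuous at any simple stationary limit whose gap distribution $F_0$ is continuous. If that limit has intensity one, the mean of $n_t(E)$ over $[0,X]$ tends to $1-F_0(t)$. By partial summation,
$$
\int_0^Xn_t(E)\rho(E)\,dE=(1-F_0(t)+o(1))\int_0^X\rho(E)\,dE.
$$
Up to $o(X^{d/2})$ and an arbitrarily small change of $t$, the left side counts the levels below $X$ whose normalized gap exceeds $t$. By Weyl's law the spacing distribution is therefore $F_0$. Taking $F_0(t)=1-e^{-t}$ completes the proof. \qed

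\section{Proof of Theorem~\ref{thm:seba}}

Let $d=3$, so that $\rho=\rho(E)\asymp R$. The levels inserted by the scatterer correspond to the zeros of the Herglotz function
$$
G_E(z):=\frac{\vol(\T)}{\rho}\Big(G(E+z/\rho)-\frac1\nu\Big).
$$
Fix a real $\chi\in C_c^\infty((\frac13,3))$ equal to $1$ on $[\frac12,\frac52]$, and write $\chi_\xi:=\chi(\lambda(\xi)/R^2)$. Put
$$
J(E):=\frac1{\rho(E)}\,P.V.\!\int\frac{\chi(u/R^2)^2\rho(u)}{u-E}\,du.
$$
The following lemma is proved in the appendix.

\begin{lem}\label{lem:cutoff}
For almost every $\alpha$, all $x_0$ and $\nu$, and each fixed $z$ with $\operatorname{Im}z>0$,
$$
\EE_E\Big|G_E(z)-\sum_\xi\frac{\chi_\xi^2}{a_\xi-z}+J(E)\Big|\to0.
$$
\end{lem}

Take $m_0=2$ in the previous section, and let $M>2|z|+1$ be an integer. Define the odd functions
$$
g(u):=\frac{\vartheta(Ru/\sqrt T)}u,\qquad
h(a):=\frac{\vartheta(a/M)-\vartheta(Ra/(\rho\sqrt T))}a .
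$$
For large $R$ the function $h$ is supported in $M\le|a|\le T$, and
\begin{multline}\label{eq:split}
\sum_\xi\frac{\chi_\xi^2}{a_\xi-z}
=\sum_\xi\frac{1-\vartheta(a_\xi/M)}{a_\xi-z}+\sum_\xi h(a_\xi)\\
+\frac1\rho\sum_\xi\chi_\xi^2\,g(\lambda(\xi)-E)
+O_z\Big(\sum_{|a_\xi|\ge M}\frac{\chi_\xi^2}{a_\xi^2}\Big).
\end{multline}
By \eqref{eq:first}, the error term has mean $O(1/M)$ over $E$.

\emph{Distant levels.} By \eqref{eq:polar}, the $\alpha$-average of the third term is $J(E)+O(R^{-1}\log R)$. Since $\|g\|_2^2\ll R/\sqrt T$, Lemma~\ref{lem:var} bounds its variance by $O(T^{-1/2})$. Almost surely, then, this term differs from $J(E)$ by $o(1)$ in $L^2(\EE_E)$.

\emph{Intermediate levels.} Put $S:=\sum_\xi h(a_\xi)\Theta(\omega_\xi)$. By \eqref{eq:first} and \eqref{eq:caps}, $S$ equals the second term except for a proportion $O(T\eta)$ of the energies. Expand $S^2$. The diagonal has mean $O(1/M)$. The off-diagonal part is
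$$
\sum_{\xi,\xi'}\Theta(\omega_\xi,\omega_{\xi'})h(a_\xi)h(a_{\xi'}),
$$
up to an error bounded by the number of pairs in \eqref{eq:close}. As $\int h=0$, Proposition~\ref{prop:corr} gives, almost surely,
$$
\limsup_{R\to\infty}\EE_E[1_{\mathrm{good}}S^2]\ll1/M.
$$

\emph{Nearby levels.} By \eqref{eq:poisson}, the first term of \eqref{eq:split} converges in distribution to the same sum over $\Pi$. That sum tends to $\Phi(z)$ as $M\to\infty$.

None of the null sets excluded here depends on $x_0$ or $\nu$. Let $R\to\infty$ and then $M\to\infty$, and use Lemma~\ref{lem:cutoff} and Corollary~\ref{cor:model}. We find that the rescaled spectrum of $H$, together with the values of $G_E$ on a countable dense subset of the upper half plane, converges in distribution to $\Pi$ together with the values of $\Phi$. By Skorokhod's theorem we may treat this convergence as almost sure.

Let $\nu_E$ be the measure representing the Herglotz function $G_E$. It is supported on the rescaled spectrum of $H$, and $\int(1+u^2)^{-1}d\nu_E=\operatorname{Im}G_E(i)$ is bounded. Hence the $G_E$ are eventually bounded on each compact subset of $\C\setminus\Pi$. By Vitali's theorem, $G_E\to\Phi$ locally uniformly there.

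Near each point of $\Pi$ there is eventually exactly one rescaled level of $H$. Integrating around that point shows that this level is a pole of $G_E$, so it is deleted from the spectrum. Between two consecutive poles $G_E$ is increasing and has exactly one zero, and this zero converges to the corresponding zero of $\Phi$. The local limit is therefore $Z$.

The two spectra interlace and so obey the same Weyl law. Since $F$ is continuous by Proposition~\ref{prop:law}, the argument of Section~\ref{sec:spacings} shows that the spacing distribution is $F$. \qed

\section{Proof of Proposition~\ref{prop:law}}

Write $s=z_+-z_-$ and $\Phi_0(z)=\Phi(z)-1/z$. Label the points of $\Pi$ so that $\ldots<e_{-1}<0<e_1<e_2<\ldots$.

\emph{Continuity.} Given the other points, $e_1$ is uniform on $(0,e_2)$. The zeros $z_\pm$ are analytic in $e_1$, with derivatives $(e_1-z_\pm)^{-2}/\Phi_0'(z_\pm)$. As $e_1\to0$ we have $z_+\sim e_1/2$, so the derivative of $z_+$ tends to $1/2$. The derivative of $z_-$ has a limit smaller than $1/2$, because poles other than $0$ and $e_1$ contribute to $\Phi_0'(z_-)$. Hence $s$ is a non-constant analytic function of $e_1$, and its law has no atoms.

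\emph{Large gaps.} The upper bound follows from $s\le e_1-e_{-1}$. By reflection, $z_+$ and $e_1-z_+$ have the same law. Therefore
$$
\Prob(s>t)\ge\Prob(z_+>t)\ge\tfrac12\Prob(e_1>2t)=\tfrac12e^{-2t}.
$$

\emph{Small gaps.} Call $e\in\Pi$ near if $|e|\le\epsilon^{3/4}$. On $[-3\epsilon,3\epsilon]$, the contribution to $\Phi$ of the other points is at most
$$
2\epsilon^{-3/4}\,|\Pi\cap[-1,1]|+\Big|\sum_{|e|>1}\frac1e\Big|+\sum_{|e|>1}\frac1{e^2}
$$
in absolute value. The three random variables here have moments of all orders, so this is at most $\epsilon^{-9/10}$ outside an event of probability $O(\epsilon^3)$. Three or more near points occur with probability $O(\epsilon^{9/4})$. We discard both events.

Suppose that $s\le\epsilon$. At $z_+$ the pole at $0$ contributes at most $-1/\epsilon$, and near points to the left of $0$ also contribute negative terms. So there must be a near point $v>z_+$. Likewise there is a near point $u<z_-$, and these are the only two. The equation $\Phi_0(z_+)=0$ gives $1/(v-z_+)\ge1/(2\epsilon)$, so $v\le3\epsilon$. Similarly $u\ge-3\epsilon$.

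Write $(u,v)=\epsilon(-x,y)$ with $0<x,y\le3$. For fixed $x$ and $y$, the numbers $z_\pm/\epsilon$ converge in probability to the critical points of $z(z+x)(z-y)$. These are at distance $\frac23\sqrt{x^2+xy+y^2}$. By dominated convergence,
$$
\frac{F(\epsilon)}{\epsilon^2}\to\operatorname{area}\{x,y>0:x^2+xy+y^2\le\tfrac94\}=\frac{\pi\sqrt3}4 .
$$
This completes the proof. \qed

\appendix
\section{Justification of the spectral cutoff}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
Let $\mathfrak n:=\vol(\T)\sum_j|\psi_j(x_0)|^2\delta_{E_j}$ and $w:=E+z/\rho$. Write $\chi_R(u)=\chi(u/R^2)$. Then
\begin{equation}\label{eq:G}
\vol(\T)G(w)=\int\frac{\chi_R(u)^2}{u-w}\,d\mathfrak n(u)+\int\Big(\frac{1-\chi_R(u)^2}{u-w}-\frac u{u^2+1}\Big)d\mathfrak n(u).
\end{equation}
In the second integral we may replace $w$ by $E$ and $d\mathfrak n$ by $\rho(u)\,du$. By \eqref{eq:weyl} and partial integration, the error is $O(\log R)$. As in \cite[Appendix~A]{Kurlberg}, we use
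$$
P.V.\!\int_0^\infty\Big(\frac1{u-E}-\frac1u\Big)\sqrt u\,du=2\sqrt E\;P.V.\!\int_0^\infty\frac{dy}{y^2-1}=0.
$$
It shows that the second integral equals $-\rho J(E)+O(\log R)$.

The first integral in \eqref{eq:G} is $((H-w)^{-1}v,v)$, where $v:=\vol(\T)^{1/2}\chi_R(H)\delta_{x_0}$. By \eqref{eq:weyl},
$$
\|v\|^2=\sum_\xi\chi_\xi^2+O(R^2).
$$
Since $\operatorname{Im}w\gg1/R$, replacing $H$ by $H'$ costs $o(1)$.

For non-resonant $\xi$ we have $(\chi_R(H)-\chi_\xi)\varphi_\xi=\phi(H)(H-\lambda(\xi))\varphi_\xi$, where
$$
\phi(u):=\frac{\chi_R(u)-\chi_\xi}{u-\lambda(\xi)}\ll\frac1{R^2+|u|}.
$$
By \eqref{eq:weyl}, $\int\phi^2\,d\mathfrak n\ll1$. Cauchy--Schwarz then shows that the value of $(\chi_R(H)-\chi_\xi)\varphi_\xi$ at $x_0$ is $O(R^{-30})$. Hence, by Lemma~\ref{lem:quasi},
$$
|(v,\varphi'_\xi)|^2=\chi_\xi^2+O(R^{-1/2}).
$$
There are $O(R^{3-\delta/2})$ resonant $\xi$. So the component of $v$ orthogonal to all the $\varphi'_\xi$ has squared norm $O(R^{3-\delta/2})$. Consequently the spectral measure of $v$ for $H'$ differs from $\sum_\xi\chi_\xi^2\delta_{\lambda(\xi)}$ by $O(R^{3-\delta/2})$ in total variation.

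Finally, $\EE_E|u-w|^{-1}\ll R^{-2}\log R$ uniformly in $u\in\R$. Thus the first integral in \eqref{eq:G} equals $\rho\sum_\xi\chi_\xi^2/(a_\xi-z)$, up to an error whose absolute value has mean $O(R^{1-\delta/2}\log R)$. Dividing by $\rho$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABR} C. Aistleitner, V. Blomer and M. Radziwi{\l}{\l}, Triple correlation and long gaps in the spectrum of flat tori, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{AW} M. Aizenman and S. Warzel, On the ubiquity of the Cauchy distribution in spectral problems, \emph{Probab. Theory Related Fields} 163 (2015).

\bibitem{AS} S. Albeverio and P. \v{S}eba, Wave chaos in quantum systems with point interaction, \emph{J. Stat. Phys.} 64 (1991).

\bibitem{BT} M. V. Berry and M. Tabor, Level clustering in the regular spectrum, \emph{Proc. Roy. Soc. London A} 356 (1977).

\bibitem{BGS} E. Bogomolny, U. Gerland and C. Schmit, Singular statistics, \emph{Phys. Rev. E} 63 (2001).

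\bibitem{BGiS} E. Bogomolny, O. Giraud and C. Schmit, Nearest-neighbor distribution for singular billiards, \emph{Phys. Rev. E} 65 (2002).

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori, \emph{Ann. of Math.} 161 (2005).

\bibitem{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz, The perturbatively stable spectrum of a periodic Schr\"odinger operator, \emph{Invent. Math.} 100 (1990).

\bibitem{Friedlander} L. Friedlander, On the spectrum of the periodic problem for the Schr\"odinger operator, \emph{Comm. Partial Differential Equations} 15 (1990).

\bibitem{Hormander} L. H\"ormander, The spectral function of an elliptic operator, \emph{Acta Math.} 121 (1968).

\bibitem{Kallenberg} O. Kallenberg, On the structure of stationary flat processes, \emph{Z. Wahrsch. Verw. Gebiete} 37 (1976).

\bibitem{Kendall} D. G. Kendall, On the number of lattice points inside a random oval, \emph{Quart. J. Math.} 19 (1948).

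\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori, arXiv:2601.03209.

\bibitem{Kurlberg} P. Kurlberg, Level repulsion for arithmetic toral point scatterers in dimension $3$, arXiv:1805.02428.

\bibitem{Lutsko} C. Lutsko, Spacing statistics for a point scatterer on the cubic three-torus, arXiv:2610.10031.

\bibitem{Major} P. Major, Poisson law for the number of lattice points in a random strip with finite area, \emph{Probab. Theory Related Fields} 92 (1992).

\bibitem{Marklof} J. Marklof, Pair correlation densities of inhomogeneous quadratic forms, \emph{Ann. of Math.} 158 (2003); part II, \emph{Duke Math. J.} 115 (2002).

\bibitem{PS} L. Parnovski and A. V. Sobolev, Bethe--Sommerfeld conjecture for periodic operators with strong perturbations, \emph{Invent. Math.} 181 (2010).

\bibitem{RU} Z. Rudnick and H. Uebersch\"ar, On the eigenvalue spacing distribution for a point scatterer on the flat torus, \emph{Ann. Henri Poincar\'e} 15 (2014).

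\bibitem{Sarnak} P. Sarnak, Values at integers of binary quadratic forms, in \emph{Harmonic analysis and number theory}, CMS Conf. Proc. 21 (1997).

\bibitem{Seba} P. \v{S}eba, Wave chaos in singular quantum billiard, \emph{Phys. Rev. Lett.} 64 (1990).

\bibitem{Sinai} Ya. G. Sinai, Poisson distribution in a geometric problem, \emph{Adv. Soviet Math.} 3 (1991).

\bibitem{VK} J. M. VanderKam, Correlations of eigenvalues on multi-dimensional flat tori, \emph{Comm. Math. Phys.} 210 (2000).

\bibitem{Zelditch} S. Zelditch, Level spacings for integrable quantum maps in genus zero, \emph{Comm. Math. Phys.} 196 (1998).

\end{thebibliography}

\end{document}
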